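\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Li}{\operatorname{Li}_2}
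\newcommand{\trel}{T_{\rm rel}}

\begin{document}
\title[The sharp threshold for the Duarte KCM]{The sharp threshold for the Duarte
kinetically constrained model and an optimal bound for supercritical rooted models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a kinetically constrained model (KCM) a site can be resampled only when suitable
nearby sites are empty. As the density $q$ of empty sites vanishes, the relaxation
time and the infection time are known to grow like $e^{\Theta((\log q)^4/q^2)}$ for the
Duarte KCM and like $e^{\Theta((\log q)^2)}$ for supercritical rooted KCM. We prove that
for the Duarte KCM the logarithm of both times is
\[
\frac{\big((\log 2q)^2+\kappa\big)^2}{64\,q^2\log 2}\,\big(1+O(\sqrt q)\big),
\]
with an explicit constant $\kappa\approx1.517$. This gives the sharp threshold and all
its logarithmic corrections. The proof shows that both times equal
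$T^{\log_2T+O(\log\log T)}$, where $T$ is the median infection time of Duarte bootstrap
percolation, and it determines $\log T$ up to a factor $1+O(\sqrt q)$. We also prove
that the time scales of every two-dimensional supercritical rooted KCM are at least
$e^{(1-o(1))(\log q)^2/(4\log 2)}$, and that this constant is optimal.
\end{abstract}
\maketitle

\section{Introduction}
Kinetically constrained models (KCM) are Glauber dynamics used to describe liquids
close to the glass transition (see \cite{HT} for a recent account). A two-dimensional
KCM is specified by an \emph{update family} $\cU$, a finite list of finite subsets of
$\Z^2\setminus\{0\}$. A site $x$ may change its state only while $x+X$ is empty for some
$X\in\cU$, and at equilibrium sites are empty independently with probability $q$. If the
same constraint is used only to empty sites, one obtains the $\cU$-bootstrap process.
The basic problem is to find how three quantities grow as $q\downarrow0$: the
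relaxation time $\trel$ of the KCM, the first time $\tau_0$ at which the stationary KCM
empties the origin, and the median $T$ of the corresponding time for the bootstrap
process.

Mar\^ech\'e, Martinelli and Toninelli \cite{MMT} proved lower bounds matching the upper
bounds of Martinelli, Morris and Toninelli \cite{MMoT} in two cases. They showed that
$\log\trel$ and $\log\E_\mu(\tau_0)$ are $\Theta((\log q)^2)$ for \emph{supercritical
rooted} families, and $\Theta((\log q)^4/q^2)$ for the \emph{Duarte} family
\cite{Duarte}, whose constraint asks for two empty sites among the North, South and
West neighbours. The Duarte family belongs to the critical class of \cite{BSU}, and
estimates up to constant factors in the exponent have since been developed for that
whole class \cite{HMaT,HM,H}. To our knowledge, the constant itself has been found for
critical KCM only in the two-neighbour case, by Hartarsky, Martinelli and Toninelli
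\cite{HMT}. There $\log\tau_0\sim2\log T$. For the Duarte model $\log\tau_0$ and
$\log T$ have different orders.

Our main result (Theorem \ref{thm:Duarte} and Corollary \ref{cor:Duarte}) is that for
the Duarte KCM
\begin{equation}\label{eq:main}
\log\E_\mu(\tau_0)=\frac{\big((\log 2q)^2+\kappa\big)^2}{64\,q^2\log 2}
\,\big(1+O(\sqrt q)\big),
\end{equation}
where, with $\Li(s)=-\int_0^1\log(1-sy)\,dy/y$,
\begin{equation}\label{eq:kappa}
\kappa=\frac{5\pi^2}{6}+4\Li(-2)-2(\log 2)^2\approx1.517 .
\end{equation}
The same formula holds for $\trel$ and, with high probability, for $\tau_0$. In
particular the constant left open in \cite{MMT} is $1/(64\log2)$.

Formula \eqref{eq:main} combines two statements. The first is the relation
\begin{equation}\label{eq:relation}
\log_2\E_\mu(\tau_0)=(\log_2T)^2+O(\log T\,\log\log T)
\end{equation}
between the KCM and its bootstrap process. The second is
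\[
\log T=\frac{(\log 2q)^2+\kappa}{8q}\,\big(1+O(\sqrt q)\big).
\]
Here the order of $\log T$ is due to Mountford \cite{Mountford} and the leading term
$(\log q)^2/(8q)$ to Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS}. The next
two terms are new, and our proof does not use \cite{BDMS}. For corrections of this kind
in other bootstrap models see \cite{DEH,HTe}.

Our second result (Theorem \ref{thm:rooted}) is that, for every supercritical rooted
family,
\[
\log_2\E_\mu(\tau_0)\ge\tfrac14\theta_q^2-O(\theta_q\log\theta_q),\qquad
\theta_q=\log_2(1/q).
\]
Equality holds when $\cU$ contains two non-parallel rules of size one. The basic example
is the two-dimensional East model, for which Chleboun, Faggionato and Martinelli
\cite{CFM} found the constant $1/4$, with error $O(\theta_q^{3/2})$. Thus, to leading
order, no supercritical rooted model is faster than East. We do not determine the
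constant for each supercritical rooted family. It does depend on the family, being $1/2$
for $\{\{-\vec e_1\}\}$ \cite{CMRT}. We also leave open whether \eqref{eq:relation} holds
for other critical families with infinitely many stable directions.

The picture behind \cite{MMT,MMoT} is that rare droplets, of density $2^{-\theta}$, move
like the empty sites of an East model. For the Duarte KCM those papers use a
one-dimensional East model. To get the constant one must also keep the vertical
positions of the droplets. The nearest droplet is at distance about $2^n$, where
$n=\theta/2$. To bring it to the origin, the process must create, simultaneously, one
droplet at each scale $2^k$, $k\le n$. The $k$-th droplet has about $4^k$ possible
positions, so the cost is $\prod_{k\le n}2^{\theta-2k}\approx2^{\theta^2/4}$. This is the
balance between energy and entropy found in \cite{CFM}. In Section \ref{sec:general} we
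prove it in a form that requires neither an oriented constraint (for the lower bound)
nor a perfect environment (for the upper bound). Sections \ref{sec:rooted} and
\ref{sec:Duarte} contain the two applications.

\section{Models and notation}
\subsection{Notation}
Let $\mu$ be the product measure on $\{0,1\}^{\Z^2}$ under which a site is \emph{empty}
(state $0$) with probability $q=1-p$. We write $Y=Y(\omega)$ for the set of empty sites
and $\omega^x$ for $\omega$ flipped at $x$. The words increasing and decreasing refer to
the set $Y$. We denote by $\mu_\Lambda$ and $\var_\Lambda$ the mean and the variance with
respect to the variables in $\Lambda$. As for any product measure,
\begin{equation}\label{eq:ES}
\mu_{\Lambda\cup\Lambda'}(\var_\Lambda f)\le\var_{\Lambda\cup\Lambda'}f\le
\mu_{\Lambda\cup\Lambda'}(\var_\Lambda f+\var_{\Lambda'}f).
\end{equation}
Distances are taken in the supremum norm $\|\cdot\|$, and $[n]=\{1,\dots,n\}$. A
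$j\times h$ rectangle of $\Z^2$ has $j$ columns and $h$ rows, and its \emph{right side} is
its last column. The length of a horizontal or vertical interval is its number of sites.

Throughout, $q$ is sufficiently small and
\[
L=\log(1/q).
\]
Asymptotic notation and the abbreviation w.h.p.\ (with probability tending to one) refer
to $q\downarrow0$. Implicit constants depend at most on $\cU$.

\subsection{Models}
Let $c_x(\omega)$ be the indicator that $x+X\subseteq Y(\omega)$ for some rule $X\in\cU$.
The KCM has generator $\sum_xc_x(\mu_xf-f)$ and Dirichlet form
$\cD(f)=\sum_x\mu(c_x\var_xf)$. It is reversible for $\mu$, and $\bbP_\mu$, $\E_\mu$ refer
to the stationary process. The flip $\omega\to\omega^x$ is \emph{legal} if
$c_x(\omega)=1$. The reverse of a legal flip is legal, and a legal flip stays legal if
other sites are emptied.

The bootstrap process started from $Z\subseteq\Z^2$ is given by $Z(0)=Z$ and
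\[
Z(t+1)=Z(t)\cup\{x: x+X\subseteq Z(t)\text{ for some }X\in\cU\}.
\]
The sites of $Z(t)$ are \emph{infected} at time $t$, and $[Z]=\bigcup_tZ(t)$ is the
\emph{closure} of $Z$. We let $T$ be the least $t$ with $\mu(0\in Y(t))\ge1/2$.

\section{General bounds for $\tau_0$ and $\trel$}\label{sec:general}
The relaxation time $\trel$ is the best constant in the inequality
$\var f\le\trel\,\cD(f)$ for local functions $f$, and
$\tau_0=\inf\{t\ge0:\omega_0(t)=0\}$. It is known \cite[Section 2.2]{MMoT} that
\begin{equation}\label{eq:compare}
\E_\mu(\tau_0)\le\trel/q .
\end{equation}
By \eqref{eq:compare} and Markov's inequality, a w.h.p.\ lower bound on $\tau_0$ and an
upper bound on $\trel$ control all of $\tau_0$, $\E_\mu(\tau_0)$ and $\trel$, up to factors
$q^{O(1)}$.

\subsection{A bottleneck with entropy}
\begin{definition}
Two locally finite subsets of $\R^2$ are \emph{compatible} if, for each point $z$ of
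either set and each $i\in\{1,2\}$, the other set contains a point $z'$ with
$\|z'-z\|\le1$ and $z'_i\le z_i$. A finite sequence of sets is \emph{rooted} if
consecutive terms are compatible. An \emph{$n$-cascade} is a sequence of points
$z^0,\dots,z^n$, at mutual distances larger than $1$, such that
$\|z^k-z^0\|\le r_k:=(2k+5)2^k$ for all $k$.
\end{definition}
Let $\Lambda_n=[-\alpha_n,\beta_n]^2\subset\R^2$, with $\alpha_n=4(2^n-1)$ and
$\beta_n=(2n+1)2^n-1$. Then
\begin{equation}\label{eq:ab}
\alpha_n=2\alpha_{n-1}+4,\qquad\beta_n=\alpha_{n-1}+2\beta_{n-1}+5,\qquad
\alpha_n+\beta_n=r_n-5 .
\end{equation}
The next proof follows the induction of Mar\^ech\'e \cite{Mareche}, which bounds the
number of points that must appear. We also record where they are.

\begin{lemma}\label{lem:cascade}
Let $(P_t)_{t\ge0}$ be a rooted sequence whose last term contains $y$, and suppose that
$P_0\cap(y+\Lambda_n)=\emptyset$. Then $P_t\cap(y+\Lambda_n)$ contains an $n$-cascade for
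some $t$.
\end{lemma}
\begin{proof}
The case $n=0$ is trivial. Assume the lemma for $n-1$, take $y=0$, and suppose that no
$P_t\cap\Lambda_n$ contains an $n$-cascade. Since $\Lambda_n$ has diameter at most $r_n$,
\begin{itemize}
\item[$(*)$] if $P_t\cap\Lambda_n$ contains an $(n-1)$-cascade, then every point of
$P_t\cap\Lambda_n$ is within distance $1$ of that cascade.
\end{itemize}
Write $\alpha=\alpha_{n-1}$ and $\beta=\beta_{n-1}$. By induction some
$P_s\cap\Lambda_{n-1}$ contains an $(n-1)$-cascade, so
\begin{equation}\label{eq:core}
\emptyset\ne P_s\cap\Lambda_n\subseteq[-\alpha-1,\beta+1]^2 .
\end{equation}
Let $C=[-\alpha-1,\alpha+\beta+2]^2$ and let $C^j$ be its closed $j$-neighbourhood. By
\eqref{eq:ab}, $C^3+\Lambda_{n-1}=\Lambda_n$. Put $I_t=P_t\cap C^1$ and
$O_t=P_t\setminus C^1$. We show by downward induction on $t\le s$ that
$P_t\cap(C^3\setminus C)=\emptyset$ and that $(I_s,I_{s-1},\dots,I_t)$ and
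$(O_s,O_{s-1},\dots,O_t)$ are rooted. For $t=0$ this gives $I_0\neq\emptyset$, a
contradiction.

The case $t=s$ follows from \eqref{eq:core}. Assume the statement for $t\ge1$. Each point
of $P_{t-1}$ is within distance $1$ of $P_t$, so it lies in $C^1$ or outside $C^2$. Hence
$I_{t-1}$ is at distance more than $1$ from $O_t$, and $O_{t-1}$ from $I_t$. Both
sequences therefore stay rooted when the index $t-1$ is added. For $t-1\le r\le s$, the
points of $I_r$ are at distance more than $1$ from those of $O_r$. Moreover $I_r$ is not
empty and, by compatibility, the minimum of each coordinate over $I_r$ does not depend on
$r$. By \eqref{eq:core} it lies in $[-\alpha-1,\beta+1]$.

Suppose that $x\in I_{t-1}\setminus C$. Then $x_i>\alpha+\beta+2$ for some $i$, so
$x+\Lambda_{n-1}\subseteq\{z:z_i>\beta+2\}$ does not meet $I_s$. By the lemma for $n-1$,
some $I_r\cap(x+\Lambda_{n-1})$ contains an $(n-1)$-cascade. A point of $I_r$ with minimal
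$i$-th coordinate then contradicts $(*)$.

Suppose that $x\in O_{t-1}\cap C^3$. Since $O_s\cap\Lambda_n=\emptyset$, some
$O_r\cap(x+\Lambda_{n-1})$ contains an $(n-1)$-cascade. Now any point of $I_r$ contradicts
$(*)$. Thus $P_{t-1}\cap(C^3\setminus C)=\emptyset$.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:marks}
Let $\psi$ be an invertible linear map of $\R^2$ such that each closed ball of radius $1$
contains at most $N$ points of $\psi(\Z^2)$. Suppose that each configuration $\omega$ is
assigned a set $\cM(\omega)\subseteq\Z^2$ of marked sites so that:
\begin{enumerate}[(a)]
\item the event $\{x\in\cM\}$ has probability at most $\varrho$ and depends only on the
sites $y$ with $\|\psi(y-x)\|\le1/2$;
\item $\psi(\cM(\omega))$ and $\psi(\cM(\omega'))$ are compatible whenever $\omega,\omega'$
differ by a legal flip.
\end{enumerate}
Let $\vartheta=-\log_2(N\varrho)$ and let $\tau_\cM$ be the first time at which a site $x$
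with $\|\psi(x)\|\le1$ is marked. There is an absolute constant $C$ such that, if
$\vartheta\ge C$,
\[
\bbP_\mu\big(\tau_\cM\le\varrho\,2^{\vartheta^2/4-C\vartheta\log\vartheta}\big)\le
2/\vartheta .
\]
\end{proposition}
\begin{proof}
Let $n$ be the largest integer with $r_n^2\le2^\vartheta/\vartheta$, so that
$n=\vartheta/2-O(\log\vartheta)$. The set $\Xi=\{x\in\Z^2:\|\psi(x)\|\le r_n\}$ satisfies
$|\Xi|\varrho\le Nr_n^2\varrho\le1/\vartheta$. Let $\cB$ be the event that
$\psi(\cM\cap\Xi)$ contains an $n$-cascade. By (a), the points of a given cascade are
marked independently. Since $r_k\le2^{k-n}r_n$,
\[
\mu(\cB)\le|\Xi|\varrho\prod_{k=1}^nNr_k^2\varrho\le\prod_{k=1}^n4^{k-n}=2^{-n(n-1)} .
\]
Suppose that $\tau_\cM\le t$ and that no site of $\Xi$ is marked at time $0$. List the
successive states of $\Xi$ up to time $\tau_\cM$, and complete each of them by empty sites
outside $\Xi$. Consecutive configurations of the list differ by a legal flip. For
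$\|y\|\le1$, the completion does not change the marks in $\psi^{-1}(y+\Lambda_n)$, by (a)
and \eqref{eq:ab}. So (b) and Lemma \ref{lem:cascade} show that some flip in $\Xi$ during
$[0,t]$ ends in $\cB$. By reversibility, the mean number of such flips is at most
$t|\Xi|\mu(\cB)$. Hence
$\bbP_\mu(\tau_\cM\le t)\le\big(1+t\varrho^{-1}2^{-n(n-1)}\big)/\vartheta$, and we take
$t=\varrho\,2^{n(n-1)}$.
\end{proof}

\subsection{Three Poincar\'e inequalities}
The first inequality lets us impose likely constraints at no cost. It is a variant of an
inequality of Martinelli and Toninelli \cite{MT}.

\begin{lemma}\label{lem:likely}
Let $\prec$ be a translation invariant total order on $\Z^2$. Let $\cE_1,\cE_2$ be events
depending on finite sets $\Delta_1\subseteq\Delta_2\subseteq\{y:y\prec0\}$ respectively,
with $\sum_i(|\Delta_i|+1)\mu(\cE_i^c)\le1/6$. Let $\chi_x$ be the indicator of the
translate of $\cE_1\cap\cE_2$ by $x$. Then $\var f\le6\sum_x\mu(\chi_x\var_xf)$ for all
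local $f$.
\end{lemma}
\begin{proof}
Write $f=\sum_Sf_S$, where $f_S$ is a multiple of $\prod_{y\in S}(\omega_y-p)$. These terms
are orthogonal. Let $g_x=f-\mu_xf=\sum_{S\ni x}f_S$ and let $E_x$ be the average over
$\{y:y\prec x\}$. Then $E_xg_x=\sum_{\min S=x}f_S$, so
$\var f=\sum_x\mu((E_xg_x)^2)$.

Write $1=\chi_x+\chi_{x,1}+\chi_{x,2}$, where the last two terms are the translated
indicators of $\cE_1^c$ and $\cE_1\setminus\cE_2$. By Jensen's inequality,
$\mu((E_x(\chi_xg_x))^2)\le\mu(\chi_x\var_xf)$. Let $g_{x,i}$ be the average of $g_x$ over
$\{y:y\prec x\}\setminus(x+\Delta_i)$. By the Cauchy--Schwarz inequality,
\[
\mu\big((E_x(\chi_{x,i}g_x))^2\big)=\mu\big((E_x(\chi_{x,i}g_{x,i}))^2\big)\le
\mu(\cE_i^c)\,\mu(g_{x,i}^2).
\]
A term $f_S$ appears in $g_{x,i}$ only if $\min S\in x+(\Delta_i\cup\{0\})$. Hence
$\sum_x\mu(g_{x,i}^2)\le(|\Delta_i|+1)\var f$. Altogether
$\var f\le3\sum_x\mu(\chi_x\var_xf)+\frac12\var f$.
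\end{proof}

The second inequality concerns a long-range East dynamics on a diluted lattice. Its proof
is a two-dimensional version of the bisection method of \cite{CMRT}. (East dynamics on
random grids also appear in \cite{Couzinie}.) Fix integers $M,n\ge1$ and, for
$0\le k\le n$, define
\begin{equation}\label{eq:Bk}
a_k=2^kM(4n+k),\quad b_k=2^kM(7n-k),\quad B_k=[a_k,b_k]^2,\quad\bbD=[-b_n,0]^2,
\end{equation}
the squares being taken in $\Z^2$. Suppose that some points of $\bbD$, including $0$, are
declared \emph{targets}, and that some targets are declared \emph{hubs}. The hubs are
\emph{dense} if every $M\times M$ square in $[-b_n,-a_0]^2$ contains one.

Dense hubs have the following halving property. Let $k<n$, $m=2^kM$, $u\in\bbD$ and
$y\in B_{k+1}$, and let $S'$ be a non-empty subset of $\bbD\cap(u+y+[0,m)^2)$. Then the set
$H$ of hubs in $u+\lfloor y/2\rfloor+[0,m)^2$ satisfies
\begin{equation}\label{eq:halving}
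H\subseteq u+B_k,\qquad S'-H\subseteq B_k,\qquad|H|\ge4^k .
\end{equation}
Indeed, $a_{k+1}=2(a_k+m)$ and $b_{k+1}=2(b_k-m)$, so the coordinates of
$\lfloor y/2\rfloor$ and $\lceil y/2\rceil$ lie in $[a_k+m,b_k-m]$. This gives the two
inclusions for the whole square that defines $H$. They force that square to lie in
$[-b_n,-a_0]^2$, and it consists of $4^k$ squares of side $M$.

\begin{proposition}[Bisection]\label{prop:bisection}
Let $\nu$ be a product of finite probability spaces indexed by $\bbD$. Suppose that for
each $u$ an event ``$u$ is seeded'' is given, which depends only on the coordinate $u$ and
has probability $2^{-\theta}$. Let $\hat c_v$ be the indicator that $v$ is a target and
that $v-B_0$ contains a seeded hub. Let $\cA$ be the event that $-B_n$ contains a seeded
hub. If the hubs are dense, then for all $f$
\[
\nu(\id_\cA\var_0f)\le(21n)^{2n}\,2^{\theta^2/4+\theta}\sum_{v\in\bbD}\nu(\hat c_v\var_vf).
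\]
\end{proposition}
\begin{proof}
Let $\cQ=\sum_v\hat c_v\var_vf$ and $F(u)=\{v\in\bbD:v_1>u_1,\ v_2>u_2\}$. Put $\gamma_0=1$
and $\gamma_{k+1}=432n^2\max(1,2^{\theta-2k})\gamma_k$. We claim that, for each hub $u$ and
each set of targets $S\subseteq u+B_k$,
\begin{equation}\label{eq:induction}
\nu_{F(u)}(\var_Sf)\le\gamma_k\,\nu_{F(u)}(\cQ)\qquad\text{whenever $u$ is seeded.}
\end{equation}
For $k=0$ this follows from \eqref{eq:ES}, since $\hat c_v=1$ for $v\in S$.

Assume \eqref{eq:induction} for $k$, let $S\subseteq u+B_{k+1}$, and write $E=\nu_{F(u)}$.
Split $S$ into at most $36n^2$ sets $S'$ as in \eqref{eq:halving}. Fix one of them with
its set $H$, which is disjoint from $S'$. The event $\cA'$ that some point of $H$ is
seeded has probability at least $\frac12\min(1,2^{2k-\theta})$. With $g=f-\nu_{S'}f$ we
have
\[
E(g^2)=E(\var_Hg)+E\big((\nu_Hg)^2\big),\qquad
\nu(\cA')E\big((\nu_Hg)^2\big)\le2E(\id_{\cA'}g^2)+2E(\var_Hg).
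\]
Also $E(\var_Hg)\le E(\var_Hf)$, because $\nu_H$ and $\nu_{S'}$ are commuting orthogonal
projections. Therefore
\[
E(\var_{S'}f)\le\frac3{\nu(\cA')}\Big(E(\var_Hf)+E(\id_{\cA'}\var_{S'}f)\Big).
\]
The first term in the bracket is at most $\gamma_kE(\cQ)$. For the second, split $\cA'$
according to the lexicographically first seeded point $v$ of $H$. The event that this
point is $v$ does not depend on the coordinates in $F(v)\subseteq F(u)$, and
$S'\subseteq v+B_k$. Applying \eqref{eq:induction} at $v$ and summing over these disjoint
events gives $\gamma_kE(\cQ)$ again. Summing over $S'$ with \eqref{eq:ES} proves the
claim.

The same splitting of $\cA$, with $S=\{0\}$ and $k=n$, gives
$\nu(\id_\cA\var_0f)\le\gamma_n\nu(\cQ)$. Finally
$\sum_{k\ge0}(\theta-2k)_+\le\theta^2/4+\theta$.
\end{proof}

The third inequality realises one long-range move by legal flips inside a thin corridor.
It uses the classical East path \cite{CDG} with whole layers in place of sites, in the
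spirit of \cite{MMoT}.

\begin{lemma}[Corridors]\label{lem:corridor}
Let $\Gamma$ be a disjoint union of layers $\Gamma_1,\dots,\Gamma_r$, each of at most $m$
sites, and let $y\in\Gamma_r$. Put $S_0=\emptyset$. Let $S_i$ be the set of sites of
$\Gamma_i$ that are eventually infected if the bootstrap process starts from
$S_{i-1}\cup(Y\cap\Gamma_i\setminus\{y\})$ and may infect only sites of $\Gamma_i$. Then,
for an absolute constant $C$ and all local $f$,
\[
\mu(\id_{\{y\in S_r\}}\var_yf)\le(2mr/q)^{Cm\log(2r)}\sum_{x\in\Gamma}\mu(c_x\var_xf).
\]
\end{lemma}
\begin{proof}
Fix $\omega$ with $\omega_y=1$ and $y\in S_r$. Call layer $i$ \emph{closed} if it agrees
with $\omega$, and \emph{open} if its set of empty sites is $S_i$. A fictitious layer $0$
is always open. While layer $i-1$ is open, layer $i$ can be switched between the two
states by at most $m$ legal flips.

Suppose that layer $i$ is open, that $0<j-i\le2^k$, and that the layers in between are
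closed. Then layer $j$ can be switched, and the others restored, by at most $3^k$
switches, with at most $k+1$ of the layers $i+1,\dots,j$ not closed at any time. This
follows by induction on $k$: open a middle layer, use it to switch layer $j$, and close
it.

Take $k=\lceil\log_2r\rceil$, open layer $r$ in this way, and then undo all the flips in
reverse order except the one at $y$. This is a legal path from $\omega$ to $\omega^y$ of
length at most $l=2m3^k$. Each of its configurations $\eta$ differs from $\omega$ in at
most $d=m(k+1)+1$ sites of $\Gamma$. So a given $\eta$ arises from at most $(mr+1)^d$
configurations $\omega$, each of weight at most $q^{-d}$ times that of $\eta$. By the
Cauchy--Schwarz inequality along the path,
\[
\mu(\id_{\{y\in S_r\}}\var_yf)\le l^2\Big(\frac{mr+1}q\Big)^d\sum_{x\in\Gamma}
\mu\big(c_x(\eta)(f(\eta^x)-f(\eta))^2\big).
\]
It remains to use $\var_xf=pq\,(f(\eta^x)-f(\eta))^2$.
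\end{proof}

\section{Supercritical rooted KCM}\label{sec:rooted}
Following \cite{BSU}, a unit vector $u$ is \emph{stable} if no rule of $\cU$ is contained
in $\{x:\langle x,u\rangle<0\}$. The family is \emph{supercritical} if some open
semicircle contains no stable vector. A supercritical family is \emph{rooted} \cite{MMoT}
if it has two linearly independent stable vectors. Recall that $\theta_q=\log_2(1/q)$.

\begin{theorem}\label{thm:rooted}
Let $\cU$ be supercritical rooted, and let $\mathsf t$ be $\trel$ or $\E_\mu(\tau_0)$. Then
\[
\log_2\mathsf t\ge\tfrac14\theta_q^2-O(\theta_q\log\theta_q).
\]
If $\cU$ contains rules $\{-v^1\}$ and $\{-v^2\}$ with $v^1,v^2$ linearly independent, then
$\log_2\mathsf t=\frac14\theta_q^2+O(\theta_q\log\theta_q)$. Both statements hold w.h.p.\
for $\mathsf t=\tau_0$.
\end{theorem}
\begin{proof}
Let $u^1,u^2$ be linearly independent stable vectors, and let $R$ be the largest
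Euclidean norm of an element of a rule. Put
$\psi(x)=-(\langle x,u^1\rangle,\langle x,u^2\rangle)/R$. For each $i$, every rule contains
a site $x$ with $\psi(x)_i\le0$ and $\|\psi(x)\|\le1$. So Proposition \ref{prop:marks}
applies with $\cM=Y$, $\varrho=q$ and $N=O(1)$. Since $\tau_0\ge\tau_\cM$, the lower bound
follows.

For the upper bound take $M=1$ and $n=\lceil\theta_q\rceil$ in \eqref{eq:Bk}, and identify
$u\in\bbD$ with the site $u_1v^1+u_2v^2$. All points of $\bbD$ are hubs, and seeded means
empty. Then $\mu(\cA^c)\le p^{4^n}\le e^{-1/q}$ and $|\bbD|=q^{-O(1)}$. So Lemma
\ref{lem:likely} applies with $\cE_1=\cE_2=\cA$ and the lexicographic order of the basis
$(v^1,v^2)$. By Proposition \ref{prop:bisection},
\[
\mu(\id_\cA\var_0f)\le2^{\theta_q^2/4+O(\theta_q\log\theta_q)}\sum_{v\in\bbD}\
\sum_{u\in v-B_0}\mu(\id_{\{\omega_u=0\}}\var_vf).
\]
Join $u$ to $v$ by a path of at most $14n$ steps $v^1$ or $v^2$, and apply Lemma
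\ref{lem:corridor} with the sites of this path as layers. This costs a factor
$2^{O(\theta_q\log\theta_q)}$. When we sum over translations, each term of $\cD(f)$ appears
$q^{-O(1)}$ times. Hence $\log_2\trel\le\frac14\theta_q^2+O(\theta_q\log\theta_q)$.
\end{proof}

\section{The Duarte KCM}\label{sec:Duarte}
From now on the rules are the three subsets of size two of
$\{-\vec e_1,\vec e_2,-\vec e_2\}$.

\begin{theorem}\label{thm:Duarte}
Consider the Duarte family, and let $\mathsf t$ be $\trel$ or $\E_\mu(\tau_0)$. Then
\[
\log_2\mathsf t=(\log_2T)^2+O(L^3/q),
\]
and the same holds w.h.p.\ for $\mathsf t=\tau_0$. Moreover, with $\kappa$ as in
\eqref{eq:kappa},
\[
\log T=\frac{(\log2q)^2+\kappa}{8q}+O(L^2/\sqrt q).
\]
\end{theorem}
Inserting the second formula into the first gives the explicit threshold.
\begin{corollary}\label{cor:Duarte}
For the Duarte KCM, $\log\trel$, $\log\E_\mu(\tau_0)$ and, w.h.p., $\log\tau_0$ are all
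equal to
\[
\frac{\big((\log 2q)^2+\kappa\big)^2}{64\,q^2\log 2}\,\big(1+O(\sqrt q)\big).
\]
\end{corollary}

\subsection{Preliminary tools: runs of the Duarte bootstrap process}
We begin with three elementary facts (compare \cite[Section 5]{MMT}).
\begin{enumerate}[(D1)]
\item The closure of a subset of a rectangle stays in that rectangle.
\item If a vertical interval $I$ and one site of $I+\vec e_1$ are infected, then all of
$I+\vec e_1$ becomes infected.
\item A \emph{stair} in a rectangle is a set of empty sites, one in each row, whose first
coordinates do not decrease from bottom to top. If a rectangle has a stair and the row
just below it is infected, then its right side becomes infected.
\end{enumerate}
Cutting a $j\times h$ rectangle into $h$ vertical strips shows that
\begin{equation}\label{eq:stair}
\mu(\text{a given $j\times h$ rectangle has no stair})\le h\,p^{\lfloor j/h\rfloor}.
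\end{equation}

Let $Z$ be finite. A \emph{run} of $Z$ is a maximal vertical interval in $[Z]$. Two runs
in the same column are separated by at least two sites. A run $I$ is a \emph{child} of a
run $J$ if $I+\vec e_1$ meets $J$. In that case $I+\vec e_1\subseteq J$ by (D2), and we call
$I+\vec e_1$ an \emph{old piece} of $J$. Each site of $Z\cap J$ outside the old pieces is a
\emph{new piece}. A \emph{portion} of $J$ is a subinterval each of whose two ends is a new
piece or an end of $J$.

The \emph{tree} $\cT(J')$ of a portion $J'$ (possibly $J'=J$) is defined recursively as the
union of $J'$ and of the trees of the children $I$ with $I+\vec e_1\subseteq J'$. Each site
of $\cT(J')$ is joined to $J'$ by a horizontal interval inside $\cT(J')$. In particular
$\cT(J')$ lies in the rows of $J'$. Note that $\cT(J)$ is the nearest-neighbour component of
$J$ in the part of $[Z]$ lying in or to the left of the column of $J$.

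\begin{lemma}[Structure of a run]\label{lem:run}
Let $J$ be a run of $Z$.
\begin{enumerate}[(a)]
\item $J$ begins and ends with a piece. Consecutive pieces are separated by at most one
site, and they are not both old.
\item Each old piece meets $Z$ or is adjacent to a new piece.
\item $\cT(J')\subseteq[Z\cap\cT(J')]$ for every portion $J'$ of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
A site of $J$ that is in no piece is not in $Z$, and its West neighbour is not in $[Z]$.
So it is infected strictly after both of its vertical neighbours. Such a site cannot be an
end of $J$, and two such sites cannot be adjacent. Since distinct children are separated
by at least two sites, (a) follows.

If an old piece does not meet $Z$, then a site of it that is infected first has a vertical
neighbour, outside the piece, that is infected earlier. This neighbour lies in $J$ and in
no old piece. By the previous paragraph it is a new piece. This proves (b).

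For (c) we use induction on the column. The trees of the children are infected by
induction. Then the old pieces of $J'$ are infected by (b) and (D2), and the remaining
sites of $J'$ by their two vertical neighbours.
\end{proof}

\subsection{Droplets and proof of Theorem \ref{thm:Duarte}}
Set
\[
\ell=\lceil20L/q\rceil,\qquad K=\lceil q^{-4}\rceil,\qquad W=7K,\qquad
\Lambda(x)=x+[-3K,3K]^2 .
\]
\begin{definition}[Droplets]
A rectangle $\mathcal R$ is a \emph{droplet} if its right side is contained in
$[Y\cap\mathcal R]$. Let $\pi_j(h)$ be the probability that a $j\times h$ rectangle is a
droplet, with $\pi_0=0$. It is non-decreasing in $j$. We put
\[
\pi=\pi_W,\qquad\rho=\max_{\ell\le h\le2\ell+1}\pi(h),\qquad\theta=\log_2(1/\rho).
\]
\end{definition}
The following lemma is of Aizenman--Lebowitz type \cite{AL}.
\begin{lemma}\label{lem:AL}
If $\Lambda$ is contained in a $W\times W$ square, then $Y\cap\Lambda$ has a run of length
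at least $\ell$ with probability at most $W^3\rho$.
\end{lemma}
\begin{proof}
Take a leftmost such run. Its children have length at most $\ell-1$. By Lemma
\ref{lem:run}(a), the lengths of the portions that start at its lower end increase by steps
of at most $\ell+2$. So one of them lies in $[\ell,2\ell+1]$. By Lemma \ref{lem:run}(c),
that portion is the right side of a droplet of width $W$. There are at most $W^3$
possibilities for it.
\end{proof}

The theorem is a consequence of three propositions. The first is proved in Section
\ref{sec:density}, independently of the other two. It shows in particular that
$\theta=\Theta(L^2/q)$, which we use freely until then.

\begin{proposition}\label{prop:density}
We have $\displaystyle\log\frac1\rho=\frac{(\log2q)^2+\kappa}{4q}+O(L^2/\sqrt q)$. Moreover
the event $\cO=\{0\in[Y\cap\Lambda(0)]\}$ has probability $O(q)$.
\end{proposition}
\begin{proposition}\label{prop:lower}
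We have $\log_2T\ge\theta/2-O(L)$ and, w.h.p., $\log_2\tau_0\ge\theta^2/4-O(L^3/q)$.
\end{proposition}
\begin{proposition}\label{prop:upper}
We have $\log_2T\le\theta/2+O(L)$ and $\log_2\trel\le\theta^2/4+O(L^3/q)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:Duarte}]
Propositions \ref{prop:lower} and \ref{prop:upper} give $\log_2T=\theta/2+O(L)$, so that
$(\log_2T)^2=\theta^2/4+O(L^3/q)$. With \eqref{eq:compare} they also give
$\log_2\mathsf t=\theta^2/4+O(L^3/q)$. The formula for $T$ follows from Proposition
\ref{prop:density}.
\end{proof}

\subsection{East-like motion of the active sites and proof of Proposition
\ref{prop:lower}}
In \cite{MMT} an algorithm attaches to each column a variable that evolves in an East-like
way. We need variables of this kind attached to sites, and defined locally.

\begin{definition}[Active sites]
A site $x$ is \emph{deep} for a finite set $Z$ if it belongs to a run of $Z$ whose tree
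contains a site at distance $K$ from $x$. It is \emph{active} in $\omega$ if it is deep for
$Y(\omega)\cap\Lambda(x)$.
\end{definition}
Since trees are connected components, a site that is deep for $Z$ is deep for any finite
$Z'$ with $Z\subseteq[Z']$.

\begin{lemma}[Locality]\label{lem:local}
Let $Z\subseteq Y(\omega)$ be finite and let $x\in[Z]$.
\begin{enumerate}[(a)]
\item If $x$ is not deep for $Z$, then $x\in[Y(\omega)\cap\Lambda(x)]$.
\item If $x$ is deep for $Z$, then $[Z]$ contains an active site $x'$ with $x'=x$ or
$x'_1<x_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be the run of $x$. In case (a), $\cT(J)\subseteq\Lambda(x)$ and Lemma
\ref{lem:run}(c) applies.

In case (b), by induction on $x_1$, we may assume that no site of a child of $J$ is deep
for $Z$. Then the tree of each child occupies at most $K$ rows and $K$ columns. Let $J'$ be
the smallest portion of $J$ that contains all the sites of $J$ within distance $K$ of $x$.
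By Lemma \ref{lem:run}(a), $J'$ lies within distance $2K+3$ of $x$. Hence
$\cT(J')\subseteq\Lambda(x)$, and $\cT(J')\subseteq[Y(\omega)\cap\Lambda(x)]$ by Lemma
\ref{lem:run}(c). Now $\cT(J')$ contains all the sites of $\cT(J)$ within distance $K$ of
$x$. It therefore contains a path from $x$ to distance $K$, and $x$ is active.
\end{proof}

\begin{lemma}\label{lem:active}
A given site is active with probability at most $\varrho:=2W^3\rho$.
\end{lemma}
\begin{proof}
If $x$ is active, then $[Y\cap\Lambda(x)]$ contains a vertical interval of length
$K\ge\ell$, or a horizontal interval of length $K$ whose right end is one of the $2K+1$
sites $x+i\vec e_2$, $|i|\le K$. In the second case consider the $K\times\ell$ rectangle on
top of that interval. If it has a stair, then by (D3) there is again a run of length at
least $\ell$. By Lemma \ref{lem:AL} and \eqref{eq:stair}, the probability is at most
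$W^3\rho+(2K+1)\ell p^{\lfloor K/\ell\rfloor}$. The last term is at most
$e^{-q^{-3/2}}\le\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
If the bootstrap process infects the origin by time $t$, then $0\in[Y\cap[-t,t]^2]$. By
Lemma \ref{lem:local}, either $\cO$ occurs or $[-t,t]^2$ contains an active site. Hence
$1/2\le O(q)+(2T+1)^2\varrho$, which is the bound on $T$.

Let $R=3K+1$ and $\Lambda^+(x)=x+[-R,R]^2$. If $\omega$ and $\omega'$ differ by a legal
flip, then for every $x$
\begin{equation}\label{eq:flip}
Y(\omega)\cap\Lambda(x)\subseteq[Y(\omega')\cap\Lambda^+(x)] .
\end{equation}
So a site $x$ that is active in $\omega$ is deep for $Y(\omega')\cap\Lambda^+(x)$. By Lemma
\ref{lem:local}(b), $\omega'$ has an active site $x'\in\Lambda^+(x)$ with $x'=x$ or
$x'_1<x_1$. Put
\[
\psi(y)=\frac1{4R^2}\,(Ry_1+y_2,\ Ry_1-y_2).
\]
Then $\|\psi(y)\|\le1/2$ whenever $\|y\|\le R$, and both coordinates of $\psi(x'-x)$ are
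non-positive. So Proposition \ref{prop:marks} applies to the set $\cM$ of active sites,
with $N=O(R^3)$ and $\vartheta=\theta-O(L)$. It gives
$\log_2\tau_\cM\ge\theta^2/4-O(L^3/q)$ w.h.p.

W.h.p.\ the process starts outside $\cO$. It must then enter $\cO$ by time $\tau_0$, through
a legal flip $\omega'\to\omega$. By \eqref{eq:flip}, $0\in[Y(\omega')\cap\Lambda^+(0)]$. Since
$\omega'\notin\cO$, Lemma \ref{lem:local} shows that $\omega'$ has an active site in
$\Lambda^+(0)$. Hence $\tau_0\ge\tau_\cM$ w.h.p.
\end{proof}

\subsection{Relaxation along good lanes and proof of Proposition \ref{prop:upper}}
Choose $h_*\in[\ell,2\ell+1]$ with $\pi(h_*)=\rho$. Let $Q_0$ be the $2W\times2h_*$ rectangle
whose bottom right corner is the origin. We tile $\Z^2$ by the \emph{cells}
\[
Q_u=Q_0+\big(2W(u_1+u_2),\,2h_*u_2\big),\qquad u\in\Z^2,
\]
and refer to a cell by its index. The cell to the right of $u$ is $u+\vec e_1$, and the cell
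above $u$ is $u+\vec e_2-\vec e_1$. The \emph{core} $D_u$ consists of the bottom left quarter
of $Q_u$ and of the bottom right corner site of $Q_u$. The configuration outside all cores
is the \emph{environment}.

A cell is \emph{seeded} if its bottom left quarter is a droplet. This has probability
$2^{-\theta}$. A cell $u$ is \emph{good} if every vertical interval of length $\ell-1$ in
$Q_u\setminus D_u$ contains an empty site, and the right half of $Q_u$ has a stair that
avoids $D_u$. Goodness depends only on the environment. By \eqref{eq:stair} it fails with
probability at most
\[
4Wh_*p^{\ell-1}+2h_*p^{\lfloor(W-1)/(2h_*)\rfloor}\le q^{14}.
\]
Say that a cell is \emph{lit} if its right side is infected, and \emph{full} if all its
sites are infected. For a good cell, (D2) and (D3) give the following, by infections inside
that cell only.
\begin{enumerate}[(i)]
\item If it is seeded, it becomes lit. (The bottom right quarter is infected first, and then
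the upper half of the stair is used.)
\item If the cell to its left is lit, it becomes full.
\item If the cell below it is full, it becomes lit.
\end{enumerate}
In (ii) and (iii) the empty sites of the core are not needed.

We use \eqref{eq:Bk} with
\[
M=\lceil q^{-2}\rceil,\qquad n=\lceil\theta/2+\log_2M\rceil=O(L^2/q).
\]
The \emph{out-lane} of $u$ consists of the cells $u+i\vec e_1$, and the \emph{in-lane} of $v$
of the cells $v-i\vec e_2$ and $v-i\vec e_2-\vec e_1$, where $0\le i\le b_0$. A lane is good
if all its cells are. A cell is a \emph{target} if its in-lane is good, and a \emph{hub} if
both of its lanes are good. Since $b_0=O(L^2/q^3)$, an in-lane and an out-lane together
contain at most $q^{-9}$ sites, and they are both good with probability at least $1-q^{10}$.

Let $v-u\in B_0$, and let $\Gamma_{u,v}$ be the union of the out-lane of $u$ and the in-lane
of $v$. Then:
\begin{equation}\label{eq:transport}
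\text{if these two lanes are good and $u$ is lit, then $v$ becomes full.}
\end{equation}
Indeed, (ii) makes the cell $(v_1,u_2)$ full, and then (iii) and (ii), used alternately, make
the cells $(v_1,u_2+1),\dots,v$ full. Only sites of $\Gamma_{u,v}$ are involved.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\cE_1$ be the event that the cell $0$ is a target. Let $\cE_2$ be the event that the hubs
are dense and that $-B_n$ contains a seeded hub. We have $\mu(\cE_1^c)\le q^{10}$. Each
$M\times M$ square of indices contains $\lfloor M/2\rfloor$ cells of the form $u+i(2,-2)$, and
the lanes of different ones are disjoint. So they are hubs independently. If the hubs are
dense, then $-B_n$ contains at least $4^n$ of them, and being seeded is independent of the
environment. Hence
\[
\mu(\cE_2^c)\le b_n^2\,2^{-\lfloor M/2\rfloor}+e^{-4^n\rho}\le e^{-\Omega(1/q^2)} .
\]

We first bound $T$. On $\cE_1\cap\cE_2$, repeated use of \eqref{eq:halving} joins a seeded hub
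of $-B_n$ to the cell $0$ by $2^n$ steps in $B_0$, all the intermediate cells being hubs. By
(i) and \eqref{eq:transport}, the origin is infected by time $(2^n+1)q^{-9}$. Thus
$\log_2T\le\theta/2+O(L)$.

We now bound $\trel$. Write $y\prec x$ if $y_1<x_1$, or if $y_1=x_1$ and $y_2>x_2$. The origin
is the last site of $Q_0$ in this order and it lies in $D_0$. So $\cE_1$ depends on at most
$q^{-9}$ sites, all preceding the origin. The event $\cE_2$ depends on $e^{O(L^2/q)}$ sites.
They lie in cells $u$ with $u_1+u_2\le-2a_0+b_0<0$, so they also precede the origin. Therefore
Lemma \ref{lem:likely} applies.

Condition on an environment in which the hubs are dense and $0$ is a target, and apply
Proposition \ref{prop:bisection} to the cores $(D_u)_{u\in\bbD}$. Averaging and using
\eqref{eq:ES} twice, we obtain
\[
\mu(\id_{\cE_1\cap\cE_2}\var_0f)\le\mu(\id_{\cE_1\cap\cE_2}\var_{D_0}f)\le
2^{\theta^2/4+O(L^3/q)}\sum_{v\in\bbD}\ \sum_{u\in v-B_0}\ \sum_{y\in D_v}
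\mu(\id_{\cE_{u,v}}\var_yf).
\]
Here $\cE_{u,v}$ is the event that $u$ is seeded and that both lanes of $\Gamma_{u,v}$ are
good. It does not depend on $D_v$.

Apply Lemma \ref{lem:corridor}, taking as layers the columns of $\Gamma_{u,v}$ up to that of
$y$. Then $m\le6h_*=O(L/q)$ and $r\le q^{-9}$. The Duarte rules involve only the current column
and the previous one. So (i) and \eqref{eq:transport} show that $\cE_{u,v}$ implies $y\in S_r$,
and
\[
\mu(\id_{\cE_{u,v}}\var_yf)\le e^{O(L^3/q)}\sum_{x\in\Gamma_{u,v}}\mu(c_x\var_xf).
\]
When we sum over translations in Lemma \ref{lem:likely}, each term of $\cD(f)$ appears
$e^{O(L^2/q)}$ times. This proves the bound on $\trel$.
\end{proof}

\subsection{Density of droplets and proof of Proposition \ref{prop:density}}
\label{sec:density}
For $t\ge0$ and $z\ge1$ let
\[
\sigma(t)=\sqrt{1-e^{-t}},\qquad w(t)=1-\sigma(t),\qquad g(z)=qz(1+z).
\]
The function $\sigma$ is concave, $\sigma'=e^{-t}/(2\sigma)$, and $e^{-t}=w(2-w)\in[w,2w]$.
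Define the decreasing function $\zeta(t)>1$ and the number $\lambda$ by
\[
q(\zeta-1)(\zeta+2)=w,\quad\text{that is,}\quad g(\zeta)=2q+w,\qquad\text{and}\qquad
\lambda=\int_0^\infty\log\zeta(t)\,dt .
\]
We shall show that $\log(1/\rho)=\lambda/q+O(L^2/\sqrt q)$. First we compute $\lambda$.

\begin{lemma}\label{lem:integral}
We have $4\lambda=(\log2q)^2+\kappa+O(\sqrt q)$.
\end{lemma}
\begin{proof}
Let $A=\zeta(0)=q^{-1/2}(1+O(\sqrt q))$ and let $t(z)$ be the inverse function of $\zeta$. Then
$\lambda=\int_1^At(z)\,dz/z$. From $e^{-t}=w(2-w)$ and $w=q(z-1)(z+2)$ we get
\[
t(z)=\big(-\log2q-2\log z\big)-\log\Big(1-\frac1z\Big)-\log\Big(1+\frac2z\Big)
-\log\Big(1-\frac{qz^2}2\Big)+O(qz).
\]
Up to errors $O(\sqrt q)$, the four terms contribute respectively
\[
\frac{(\log2q)^2-(\log2)^2}4,\qquad\frac{\pi^2}6,\qquad\Li(-2),\qquad
\frac12\Li\Big(\frac12\Big)=\frac{\pi^2}{24}-\frac{(\log2)^2}4 .\qedhere
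\]
\end{proof}

For the lower bound on $\rho$ we follow a single interval. This is the growth mechanism of
\cite[Section 2]{BDMS}, except that we use both ends and keep the exact law of the increments.

\begin{lemma}\label{lem:rholower}
We have $\log(1/\rho)\le\lambda/q+O(L^2/\sqrt q)$.
\end{lemma}
\begin{proof}
Let $d=\lceil q^{-1/2}\rceil$ and suppose that $I_0=\{1\}\times[d]$ is empty. We obtain
$I_{j+1}$ from $I_j+\vec e_1$ as follows. As long as one of the two sites above the current
interval is empty, extend the interval to the nearest such site. Then do the same downwards.
The gains at the two ends are independent copies of a variable $\xi$ with
\[
\E(z^\xi)=F(z):=\frac{p^2}{1-qz-pqz^2},
\]
and $S_j=|I_j|-d$ is a random walk. Step $j$ \emph{succeeds} if $I_j+\vec e_1$ contains an empty
site. Given the intervals, the steps succeed independently, with probabilities at least
$\sigma(q|I_j|)^2$. As long as they succeed, the intervals are infected.

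Fix $t>0$, put $s=\sigma(t)^2$, and let $z>1$ solve $F(z)=1/\sigma(t)$. This equation reads
$q(z-1)+pq(z^2-1)=p^2w(t)$, so $z\le\zeta(t)$. Let $\mathsf n=\min\{j:S_j\ge d\}$. The martingale
$s^jz^{S_j}$ is the density of another random walk, for which $\mathsf n$ is also almost surely
finite. So $\E(s^{\mathsf n}z^{S_{\mathsf n}})=1$. Reveal the extensions one at a time. When the
total gain first reaches $d$, it is at most $d+1$, and the rest of the gain in that column is
distributed as a sum of one or two fresh copies of $\xi$. Hence
$1\le\E(s^{\mathsf n})z^{d+1}F(z)^2$, and
\begin{equation}\label{eq:stage}
\E\big(\sigma(t)^{2\mathsf n}\big)\ge\sigma(t)^2\zeta(t)^{-d-1}.
\end{equation}

Cut the walk into independent stages, each ending when it has gained at least $d$. During stage
$i\ge1$ the length is at least $id$. By \eqref{eq:stage}, all the steps of the first
$\lceil\ell/d\rceil$ stages succeed with probability at least
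\[
\prod_{i=1}^{\lceil\ell/d\rceil}\sigma(qid)^2\zeta(qid)^{-d-1}\ge
\exp\Big(-O(L\ell/d)-\frac{d+1}{qd}\lambda\Big)=e^{-\lambda/q-O(L^2/\sqrt q)} .
\]
The probability that $|I_{W-1}|<\ell$ is at most
$\ell p^{\lfloor(W-1)/\ell\rfloor}\le e^{-q^{-3/2}}$, which is negligible in comparison. Stop
extending as soon as the length reaches $\ell$. We see that $Y\cap([W]\times[-2\ell,2\ell])$ has
a run of length at least $\ell$ with probability at least $q^de^{-\lambda/q-O(L^2/\sqrt q)}$.
Lemma \ref{lem:AL} completes the proof.
\end{proof}

For the upper bound we must show that merging runs does not help. In other words, the growth is
local in the sense of \cite{HTe}. We do this with a weighted count of runs. Put
\[
\eps=L\sqrt q,\qquad k_0=\lfloor q^{-1/2}\rfloor,
\]
and define $z_0\ge z_1\ge\dots\ge1$ and the weight $V$ by
\begin{equation}\label{eq:zk}
g(z_k)=2q+\big(w(qk+2\eps)-\eps q\big)_+,\qquad V(h)=\prod_{k=0}^{h-1}z_k .
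\end{equation}
Note that $z_k\le q^{-1/2}$ and that
\begin{equation}\label{eq:margin}
1-g(z_k)\ge\tfrac12\sigma(qk+2\eps)\ge\tfrac12\sqrt\eps .
\end{equation}

A \emph{pattern} in column $j+1$ is a finite sequence of pieces, from bottom to top, arranged as
in Lemma \ref{lem:run}(a). Thus new pieces are single sites and old pieces are intervals.
Consecutive pieces are separated by a gap of $0$ or $1$ sites and are not both old. The length
$|P|$ of a pattern $P$ includes the gaps. The pattern \emph{occurs} if:
\begin{itemize}
\item each new piece is empty;
\item each old piece that is not adjacent to a new piece contains an empty site;
\item for each old piece, the rectangle formed by its rows and the columns $1,\dots,j$ is a
droplet.
\end{itemize}
All these events are independent. By Lemma \ref{lem:run}, if $Z\subseteq Y$ is finite and lies in
positive columns, then the pieces of any run of $Z$ form a pattern that occurs.

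Allow only old pieces of length at most $k$, fix $z\ge1$, and set
\begin{equation}\label{eq:delta}
\delta=\sum_{m\le k}\pi_j(m)z^m(2+qmz),\qquad\bar g=(1+\delta)g(z).
\end{equation}
If $\bar g<1$ then, summing over the patterns with a given lowest site,
\begin{equation}\label{eq:gf}
\sum_{P\text{ has a new piece}}z^{|P|}\mu(P\text{ occurs})\le\frac{qz(1+\delta)^2}{1-\bar g},
\qquad
\sum_{\text{first piece of $P$ new}}z^{|P|}\mu(P\text{ occurs})\le\frac{qz(1+\delta)}{1-\bar g}.
\end{equation}
Indeed, each new piece contributes $qz$. Between two successive new pieces there is a gap, or an
old piece with two gaps. This contributes at most
\[
1+z+\sum_{m\le k}\pi_j(m)z^m(1+2z+qmz^2)\le(1+z)(1+\delta).
\]
What lies beyond an extreme new piece contributes at most
$1+\sum_{m\le k}\pi_j(m)z^m(1+qmz)\le1+\delta$.

\begin{lemma}[Short droplets]\label{lem:short}
If $z\ge1$ and $1-g(z)\ge\sqrt\eps/2$, then for all $j$
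\[
\Pi_j(z):=\sum_{m\le k_0}\pi_j(m)z^m\le\frac{2qz}{1-g(z)} .
\]
\end{lemma}
\begin{proof}
We have $\Pi_0=0$. Assume the bound for $j$, write $g=g(z)$, and take $k=k_0$ in
\eqref{eq:delta}. Since $z\le q^{-1/2}$, we have
$\delta\le3\Pi_j\le6\sqrt q/(1-g)\le24(1-g)/L$. A pattern without new pieces is a single old
piece, which must contain an empty site. So \eqref{eq:gf} gives
\[
\Pi_{j+1}\le qk_0\Pi_j+\frac{qz(1+\delta)^2}{1-\bar g}\le\big(1+O(1/L)\big)\frac{qz}{1-g}.
\qedhere
\]
\end{proof}

\begin{lemma}[All droplets]\label{lem:all}
For all $h\le W$ we have $\pi(h)\le W^2/V(h)$.
\end{lemma}
\begin{proof}
We use induction on $h$. Let $Z=Y\cap([W]\times[h])$, and let $U_j$ be the expectation of
$\sum_JV(|J|)$, where $J$ ranges over the runs of $Z$ in column $j$. Then $U_0=0$ and
$\pi(h)V(h)\le U_W$. So it is enough to prove that
\begin{equation}\label{eq:U}
U_{j+1}\le U_j+h,\qquad0\le j<W .
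\end{equation}

\emph{Step 1: reduction to one run.} Since $V(m)\le z_0^m$, \eqref{eq:gf} with no old pieces shows
that the childless runs contribute at most $hqz_0/(1-g(z_0))\le h$ to $U_{j+1}$. We charge every
other run $J$ of column $j+1$ to one of its longest children. No run is charged twice.

Let $I\subseteq\{j\}\times[h]$ be an interval of length $k$. An \emph{upper extension} of $I$ is a
gap of $0$ or $1$ sites just above $I+\vec e_1$, followed by a pattern whose first piece is new and
whose old pieces have length at most $\min(k,h-1)$. Its length includes the initial gap. Let
$\xi^+$ be the supremum of the lengths of the upper extensions whose pattern occurs, or $0$ if
there is none. Define $\xi^-$ symmetrically, and set
\[
\Phi_I=z_k^{\xi^++\xi^-}\,\id\{\text{$I+\vec e_1$ contains, or is vertically adjacent to, an
empty site}\}.
\]
If $J$ is charged to $I$, then $V(|J|)\le V(k)\Phi_I$, by Lemma \ref{lem:run} and because $(z_i)$ is
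non-increasing.

Let $\mathcal R$ be the rectangle formed by the rows of $I$ and the columns $1,\dots,j$. By Lemma
\ref{lem:run}(c), $I$ is a run if and only if $\mathcal R$ is a droplet and the two sites just above
and below $I$ are not in $[Z]$. The second event is decreasing. The function $\Phi_I$ is increasing
and does not depend on the sites of $\mathcal R$. Conditioning on $\mathcal R$ and using Harris'
inequality, we get
\[
\mu(\id_{\{I\text{ is a run}\}}\Phi_I)\le\mu(I\text{ is a run})\,\mu(\Phi_I).
\]
So \eqref{eq:U} follows once we show that $\mu(\Phi_I)\le1$. This is clear if $z_k=1$. From now on
$z=z_k>1$, $g=g(z)$ and $t=qk+2\eps$. Then $g=2q+w(t)-\eps q$ and $w(t)>\eps q$, so $qk\le2L$.

\emph{Step 2: old pieces are negligible.} Let $\delta$ and $\bar g$ be given by \eqref{eq:delta} for
old pieces of length $m\le\min(k,h-1)$. By Lemma \ref{lem:short} and \eqref{eq:margin}, the lengths
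$m\le k_0$ contribute at most $6\sqrt q/(1-g)$ to $\delta$. For the others, the induction hypothesis
and $k_0<m\le k$ give
\[
\pi_j(m)z^m\le W^2\prod_{i<m}\frac{z_k}{z_i}\le W^2\prod_{i\le k_0/2}\frac{z_{k_0}}{z_i}.
\]
For $i\le k_0/2$ we have $g(z_i)-g(z_{k_0})\ge\frac12qk_0\sigma'(3\eps)=\Omega(\sqrt{q/\eps})$. Since
$(z_{k_0}/z_i)^2\le g(z_{k_0})/g(z_i)$, the last product is at most $e^{-\Omega(1/\sqrt\eps)}$. This is
smaller than any power of $q$. Hence
\begin{equation}\label{eq:deltabound}
\delta\le\frac{7\sqrt q}{1-g}\le\frac{28(1-g)}L,\qquad\text{and in particular }\bar g<1 .
\end{equation}

\emph{Step 3: the mean of $\Phi_I$.} By \eqref{eq:gf}, the sum of $z^{|e|}\mu(e\text{ occurs})$ over
all upper extensions $e$ is at most $\bar g/(1-\bar g)$. The two extensions with a single piece show
that $\sum_e\mu(e\text{ occurs})\ge2q$. Therefore
\[
\mu(z^{\xi^+})\le1+\sum_e(z^{|e|}-1)\mu(e\text{ occurs})\le G:=\frac1{1-\bar g}-2q .
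\]
Let $a$ be the site just above $I+\vec e_1$. If $a$ is empty, then $\xi^+$ is attained by an extension
whose first piece is $a$, because an initial gap can be replaced by that piece. So, by \eqref{eq:gf},
\[
\mu(\id_{\{\omega_a=0\}}z^{\xi^+})\le\frac{qz(1+\delta)}{1-\bar g}\le2\sqrt q\,G .
\]
The same bounds hold below $I$. The variables $\xi^+$, $\xi^-$ and the state of $I+\vec e_1$ are
independent. Hence
\[
\mu(\Phi_I)\le G^2\big(1-p^k+4\sqrt q\,p^k\big)\le G^2\big(1-e^{-qk-\eps}\big)
=\big(G\,\sigma(t-\eps)\big)^2 .
\]

\emph{Step 4: conclusion.} It remains to check that $G\sigma(t-\eps)\le1$, that is,
\begin{equation}\label{eq:check}
\big(1-2q(1-\bar g)\big)\sigma(t-\eps)\le1-\bar g .
\end{equation}
Since $\bar g\le2g$ and $w(t-\eps)\le3w(t)\le3g$, the left side is at most $\sigma(t-\eps)-2q+10qg$.
The right side equals $\sigma(t)-2q+\eps q-g\delta$. So it suffices to show that
\[
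\sigma(t)-\sigma(t-\eps)+\eps q\ge g\delta+10qg .
\]
By \eqref{eq:deltabound}, the right side of this inequality is at most $8\sqrt q\,g/(1-g)$. Write
$w=w(t)$ and $\sigma=\sigma(t)$. By concavity, the left side is at least $\eps(w/(2\sigma)+q)$. By
\eqref{eq:margin} and $1/\sigma=1+w/\sigma$,
\[
\frac g{1-g}\le\frac{2w+4q}\sigma\le\frac{3w}\sigma+4q\le6\Big(\frac w{2\sigma}+q\Big).
\]
Since $\eps=L\sqrt q\ge48\sqrt q$, this proves \eqref{eq:check}.
\end{proof}

\subsubsection{Finishing the proof of Proposition \ref{prop:density}}
By \eqref{eq:zk}, $g(z_k)\ge g(\zeta(qk+2\eps))-\eps q$, so $\log z_k\ge\log\zeta(qk+2\eps)-\eps$. Since
$\zeta$ is decreasing and $\log\zeta(t)\le\min(L,e^{-t}/q)$,
\[
\log V(\ell)\ge\frac1q\int_{2\eps}^{20L}\log\zeta(t)\,dt-\eps\ell=\frac\lambda q-O(L^2/\sqrt q).
\]
Lemma \ref{lem:all} gives $\rho\le W^2/V(\ell)$. Together with Lemmas \ref{lem:integral} and
\ref{lem:rholower}, this proves the formula for $\rho$.

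On $\cO$, the origin lies in a run of $Y\cap\Lambda(0)$ of some length $m\le W$. By Lemma
\ref{lem:run}(c), this run is the right side of a droplet of width $W$. Since $m\le2^m$ and
$V(k_0)\ge2^{k_0}$, Lemmas \ref{lem:short} and \ref{lem:all} give
\[
\mu(\cO)\le\sum_{m\le W}m\,\pi(m)\le\Pi_W(2)+W^42^{-k_0}=O(q).
\]
This completes the proof.\qed

\end{document}
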